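\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The total curvature of a random central path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Interior point methods solve a linear or semidefinite program by following its central path. The total curvature of this path can be exponential in the size $n$ of the program. We show that after a Gaussian perturbation of size $\sigma$, and conditionally on feasibility, its expected value is $O(\sqrt n\log^2(n/\sigma))$, for any number of equations. The exponent $1/2$ is optimal. This gives a semidefinite counterpart of the theorem of Dedieu, Malajovich and Shub, and a smoothed form of the continuous Hirsch conjecture. The proof intersects the Gauss image of the path with random hyperplanes.
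\end{abstract}

\section{Introduction}

In convex optimization, the \emph{central path} is the curve that leads an interior point method to an optimal solution. Its \emph{total curvature} measures how far it is from being straight. It is regarded as the continuous analogue of the length of a simplex path.

For linear programs with $n$ inequalities in $m$ variables, Dedieu, Malajovich and Shub \cite{DMS} proved that the total curvature is $O(m)$ on average over the bounded cells of the arrangement of constraints. Deza, Terlaky and Zinchenko \cite{DTZ} conjectured the bound $O(n)$ for every single linear program. This \emph{continuous Hirsch conjecture} was disproved by Allamigeon, Benchimol, Gaubert and Joswig \cite{ABGJ}, whose examples have exponential total curvature. These results leave two problems.
\begin{enumerate}
\item[(1)] Is the average total curvature also polynomial for \emph{semidefinite} programs?
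\item[(2)] How much curvature can survive a small random perturbation of an \emph{arbitrary} program, in the sense of smoothed analysis \cite{ST04}?
\end{enumerate}

The known approach bounds the curvature by the degree of an algebraic curve \cite{DMS,DSV}. For a linear program this degree is exponential, but it is shared among exponentially many cells. A semidefinite program has no such family of cells, and a perturbed linear program singles out one of them. So the degree does not help with either problem.

In this paper we answer (1), and we answer (2) up to a logarithmic factor. The idea is as follows. Total curvature is $\pi$ times the expected number of tangent vectors that lie in a random hyperplane. These are the zeros of one analytic function of the path parameter. We extend the path to a chain of complex discs and count the zeros in each disc by Jensen's formula. About $\sqrt n$ discs are needed for each doubling of the parameter, and one more disc covers each end of the path.

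To state the result, let $\cS$ be the space of real symmetric $n\times n$ matrices with a fixed block diagonal structure, and let $N=\dim\cS$. Blocks of size one give linear programming, and a single block gives semidefinite programming. Let $1\le m\le N-1$. An \emph{instance} is a triple $D=(A,b,C)$, where $A\colon\cS\to\R^m$ is linear, $b\in\R^m$ and $C\in\cS$. It defines the dual pair
\[
\min\{\langle C,X\rangle: AX=b,\ X\succeq0\},\qquad
\max\{\langle b,y\rangle: A^*y+S=C,\ S\succeq0\}.
\]
Let $\cF$ be the set of instances for which $A$ is onto and both programs have positive definite feasible points. For $D\in\cF$ and $\mu>0$ there is a unique feasible triple $(X(\mu),y(\mu),S(\mu))$ with $XS=\mu I$. The total curvature of a regular curve $\gamma$ is the length of its Gauss image $\gamma'/\|\gamma'\|$. We write $K(D)$ for the largest total curvature of the four curves
\begin{equation}\label{curves}
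X(\mu),\qquad y(\mu),\qquad S(\mu),\qquad (X(\mu),y(\mu),S(\mu)),\qquad\qquad 0<\mu<\infty .
\end{equation}

\begin{theorem}\label{main}
Let $D=\bar D+\sigma G$, where $\|\bar D\|\le1$, $0<\sigma\le1$, and $G$ is a standard Gaussian vector in the space of instances. There are absolute constants $c_1,c_2,a,n_0>0$ with the following properties.

(1) For every block structure and all $m$, $\bar D$ and $\sigma$,
\[
\E\,[\,K(D)\mid D\in\cF\,]\le c_1\sqrt n\,\log^2(n/\sigma).
\]

(2) For every block structure with $n\ge n_0$ there are $m$ and $\bar D$ such that, for all $\sigma\le n^{-a}$,
\[
\E\,[\,K(D)\mid D\in\cF\,]\ge c_2\sqrt n .
\]
\end{theorem}

Taking $\bar D=0$ and $\sigma=1$, a Gaussian semidefinite program has average total curvature $O(\sqrt n\log^2n)$, although it may have of the order of $n^2$ variables. The continuous Hirsch bound $O(n)$ holds in expectation as soon as $\sigma\ge\exp(-n^{1/4})$. Conditioning on $\cF$ plays the role of averaging over cells. It matters, because $\cF$ can have exponentially small probability.

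The upper bound comes from an estimate for individual instances. Let $D\in\cF$ have optimal value $v$. Let $\alpha$ be the supremum of $\langle C,X\rangle$ over the primal feasible set, and $\beta$ the infimum of $\langle b,y\rangle$ over the dual feasible set. Put $\omega=\min\{\alpha-v,\,v-\beta\}$. At an optimal triple $(X_*,y_*,S_*)$, the Jacobian of the optimality conditions is
\[
J(U,\eta,V)=(AU,\ A^*\eta+V,\ U\circ S_*+X_*\circ V),
\]
where $U\circ V=(UV+VU)/2$. If the optimal triple is unique, $J$ is invertible, $b\ne0$ and $C\notin\im A^*$, we set
\[
\kappa(D)=\max\{2,\ \|D\|,\ \|J^{-1}\|,\ \omega\}.
\]
Otherwise we set $\kappa(D)=\infty$.

\begin{theorem}\label{det}
If $\kappa(D)<\infty$, the curves \eqref{curves} are regular and $K(D)=O(\sqrt n\,\log^2(n\kappa(D)))$.
\end{theorem}

The next lemma connects the two theorems.

\begin{lemma}\label{tail}
There is an absolute constant $c$ such that, in the setting of Theorem~\ref{main}, we have $\Prob\{\kappa(D)>t^c\mid D\in\cF\}\le1/t$ for all $t\ge n/\sigma$.
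\end{lemma}

\subsection{Outline}
Section~\ref{sec:ex} presents the example behind the lower bound, and Section~\ref{sec:pre} collects preliminaries. Theorem~\ref{main} is deduced in Section~\ref{sec:main}. Theorem~\ref{det} and Lemma~\ref{tail} are proved in Sections~\ref{sec:det} and~\ref{sec:tail}. Section~\ref{sec:int} gives a variant for integer data. Sections~\ref{sec:comp} and~\ref{sec:disc} discuss earlier work and what remains open.

\subsection{Notation}
We use the trace inner product and the Frobenius norm on $\cS$ and on its complexification $\cS_{\mathbb C}$. Thus $\|U\circ V\|\le\|U\|\|V\|$. Instances carry the Euclidean norm of their coefficients, and linear maps carry the operator norm. The smallest singular value of a matrix of full rank is $s_{\min}$. We write $Z=Z_+-Z_-$ for the decomposition of $Z\in\cS$ into positive and negative parts. Constants in $O(\cdot)$ are absolute. When a parameter $t\ge2$ has been fixed, $u\lesssim w$ means $u\le t^{O(1)}w$.

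\section{An example}\label{sec:ex}

We describe a linear program whose central path climbs a staircase. Let $n$ be large, let $k=\lfloor\sqrt{n/162}\rfloor$, and let $w=n-2k$, so that $w\ge160k^2$. In the variables $y\in\R^k$ we maximize $\langle b,y\rangle$, where $b_j=1-j/(2k)$, subject to
\[
0\le y_j\le1\quad(1\le j\le k),\qquad\quad y_1+\dots+y_k\le2k\quad\text{(repeated $w$ times).}
\]
These are $n$ inequalities. Putting them on the diagonal gives an instance $D_0\in\cF$ with $m=k$, for any block structure. Its path $y(\mu)$ satisfies
\begin{equation}\label{stair}
\frac1{1-y_j}-\frac1{y_j}=\frac{b_j}{\mu}-\lambda,\qquad\text{where }\ \lambda=\frac{w}{2k-\sum_j y_j}\in\Big[\frac w{2k},\frac wk\Big].
\end{equation}
The product $\mu\lambda$ is continuous in $\mu$ and runs from $0$ to $\infty$. So there are $\mu_1>\dots>\mu_{k-1}$ with $\mu_i\lambda(\mu_i)=(b_i+b_{i+1})/2$. They satisfy $k/(2w)\le\mu_i\le2k/w$.

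At $\mu_i$, the right side of the equation in \eqref{stair} equals $(2(i-j)+1)/(4k\mu_i)$. Its absolute value is at least $20\,|2(i-j)+1|$. Hence $y_j$ is within $1/(20\,|2(i-j)+1|)$ of $1$ for $j\le i$, and of $0$ for $j>i$. Summing the squares gives
\begin{equation}\label{corner}
\|y(\mu_i)-(e_1+\dots+e_i)\|\le\pi/40<0.08 .
\end{equation}

Suppose that a curve passes, in order, within distance $0.1$ of the points $e_1+\dots+e_i$ for $1\le i\le k-1$. The corresponding inscribed polygon has $k-3$ exterior angles, each at least $\pi/2-2\arcsin(0.2)>\pi/3$. An inscribed polygon has no more total curvature than the curve \cite{Mil}. So the curve has total curvature at least $(k-3)\pi/3$, which is of order $\sqrt n$.

\section{Preliminaries}\label{sec:pre}

We first recall facts about the central path. Then we prove the two estimates in one variable that the argument rests on. Finally, we introduce local coordinates along the path.

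\subsection{The central path}
Let $D\in\cF$. The following facts are standard \cite{dK}. The central path is real analytic. Optimal triples exist, and they are exactly the feasible triples with $XS=0$. The path is bounded as $\mu\to0$, and its limit points are optimal. Since $\ker A\perp\im A^*$, any two of its points satisfy
\begin{equation}\label{orth}
\langle X(\mu),S(\nu)\rangle+\langle X(\nu),S(\mu)\rangle=n(\mu+\nu).
\end{equation}
We also use that $X\succ0$ and $X\circ S=\mu I$ imply $XS=\mu I$. Indeed, $S\mapsto X\circ S$ is invertible and sends $\mu X^{-1}$ to $\mu I$.

\subsection{Random hyperplanes and Jensen's formula}
Crofton's formula \cite{San} says that the length of a smooth curve on the unit sphere is $\pi$ times the expected number of its intersections with the hyperplane $h^\perp$, where $h$ is standard Gaussian.

\begin{lemma}\label{jensen}
Let $g$ be holomorphic near the disc $|s-s_0|\le r$, where $s_0\in\R$. Suppose that $g$ takes values in $\mathbb C^\ell$, is real on the real axis, and satisfies $\|g\|\le M$ on the disc and $g(s_0)\ne0$. On any subinterval of $[s_0-r/2,s_0+r/2]$ where $g\neq0$, the curve $g/\|g\|$ has length at most
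\[
\pi\log_2\frac{2M}{\|g(s_0)\|}.
\]
\end{lemma}

\begin{proof}
Let $f=h^Tg$, and let $\nu$ be its number of zeros in $|s-s_0|\le r/2$. By Jensen's formula,
\[
\nu\log2\le\frac1{2\pi}\int_0^{2\pi}\log|f(s_0+re^{i\theta})|\,d\theta-\log|f(s_0)|.
\]
We have $\E|f(s)|^2=\|g(s)\|^2$, so the first term has expectation at most $\log M$. A real standard Gaussian $\xi$ has $\E\log|\xi|>-\log2$, so $\E\log|f(s_0)|\ge\log(\|g(s_0)\|/2)$. Crofton's formula bounds the length by $\pi\,\E\nu$.
\end{proof}

\subsection{Gaussian weights on a line}
The next lemma bounds a weighted measure relative to the total mass. This is what allows us to condition on a rare event.

\begin{lemma}\label{line}
Let $\rho=q\,e^{-\psi}\,1_\Omega\ge0$ be a function on $\R$, where $q$ is a polynomial of degree at most $k$ and $\psi$ is a quadratic with $0\le\psi''\le\Lambda^2$. Suppose that each point of $\Omega$ is the endpoint of a half-line that lies in $\Omega$ up to a null set. If $|\psi'|\le\Lambda$ on a measurable set $E\subset\Omega$, then
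\[
\int_E\rho\le36(k+1)^2\,\Lambda\,|E|\int_\R\rho .
\]
\end{lemma}

\begin{proof}
Let $s\in E$, and let $T$ be the first segment of length $1/\Lambda$ of its half-line. On $T$ we have $q\ge0$ and $\psi\le\psi(s)+3/2$. Markov's inequality gives $|q'|\le2k^2\Lambda\max_Tq$ on $T$. So $q\ge\frac12\max_Tq$ on a subinterval of length $1/(4(k+1)^2\Lambda)$. Therefore $\rho(s)\le8e^{3/2}(k+1)^2\Lambda\int_T\rho$. Now integrate over $E$.
\end{proof}

\subsection{Local coordinates}\label{sec:coord}
Let $X_1,S_1\succ0$ satisfy $X_1S_1=\mu_1I$. We write
\begin{equation}\label{scale}
X=X_1^{1/2}(I+P)X_1^{1/2},\qquad S=S_1^{1/2}(I+Q)S_1^{1/2},\qquad L=\{P\in\cS:A(X_1^{1/2}PX_1^{1/2})=0\}.
\end{equation}
Then $AX=AX_1$ means $P\in L$, and $S-S_1\in\im A^*$ means $Q\in L^\perp$. Moreover, $XS=\mu I$ means $(I+P)(I+Q)=(\mu/\mu_1)I$. Let $\Pi$ be the orthogonal projection onto $L$. We extend $L$, $L^\perp$ and $\Pi$ to $\cS_{\mathbb C}$.

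\begin{lemma}\label{fix}
Let $r\le1/8$, and let $P_0,Q_0\in\cS_{\mathbb C}$ have norm at most $r$. There are $P\in P_0+L$ and $Q\in Q_0+L^\perp$, holomorphic in $(P_0,Q_0)$, such that
\[
(I+P)\circ(I+Q)=I+P_0+Q_0,\qquad\|P-P_0\|,\ \|Q-Q_0\|\le4r^2 .
\]
If $P_0,Q_0$ are real and $P_0+Q_0=\delta I$, then $I+P$ and $I+Q$ are real, positive definite, and have product $(1+\delta)I$.
\end{lemma}

\begin{proof}
Put $P=P_0+\Pi W$ and $Q=Q_0+W-\Pi W$. The equation becomes $W=-P\circ Q$. On the ball $\|W\|\le r$, the right side has norm at most $4r^2\le r$ and Lipschitz constant at most $2\sqrt2\,r<1/2$. Its iterates from $W=0$ are polynomials in $(P_0,Q_0)$ with real coefficients, and they converge uniformly to a solution. The last claim follows because $\|P\|,\|Q\|\le1/4$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

Here we take Theorem~\ref{det} and Lemma~\ref{tail} for granted. Their proofs do not use this section.

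For part (1), Lemma~\ref{tail} gives $\Prob\{\log\kappa>cu\mid\cF\}\le e^{-u}$ for $u\ge\log(n/\sigma)$. Since $n\ge2$, integration gives $\E[\log^2(n\kappa)\mid\cF]=O(\log^2(n/\sigma))$. Now apply Theorem~\ref{det}.

For part (2), let $D_0$ be the instance of Section~\ref{sec:ex}, and take $t=n$ in the notation $\lesssim$. Fix $i$, and let $(X_1,y_1,S_1)$ be the central point of $D_0$ at $\mu_i$. By \eqref{stair}, the norms of $y_1$, $X_1^{\pm1}$ and $S_1^{\pm1}$ are $\lesssim1$. The linear map of $D_0$ has smallest singular value at least $1$.

Let $D=(A,b,C)$ satisfy $\|D-D_0\|\le\varepsilon\le1/2$, and form the coordinates \eqref{scale} with this $A$. Since $s_{\min}(A)\ge1/2$, there are $P_0,Q_0$ of norm $\lesssim\varepsilon$ for which the matrices in \eqref{scale} satisfy $AX=b$ and $S=C-A^*y_1$. Subtract $\Pi(P_0+Q_0)$ from $P_0$, and subtract the remaining part of $P_0+Q_0$ from $Q_0$. This keeps $AX=b$ and $S\in C+\im A^*$, and it makes $P_0+Q_0=0$.

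Let $\varepsilon$ be a sufficiently large fixed power of $1/n$. Then Lemma~\ref{fix} produces a central point of $D$ at $\mu_i$. So $D\in\cF$, and $\|y(\mu_i)-y_1\|\lesssim\varepsilon$. We may thus assume $\|y(\mu_i)-y_1\|\le0.02$ for all $i$. By \eqref{corner} and the paragraph after it, the curve $y$ has total curvature at least $(k-3)\pi/3$.

Multiplying an instance by a positive number only reparametrizes $y$. Take $\bar D=D_0/\|D_0\|$. If $a$ is large and $\sigma\le n^{-a}$, then $\|D_0\|\,\|\sigma G\|\le\varepsilon$ with probability at least $1/2$. This event implies $D\in\cF$, so $\E[K(D)\mid\cF]\ge(k-3)\pi/6$. \qed

\section{Proof of Theorem~\ref{det}}\label{sec:det}

Write $\kappa=\kappa(D)$, and take $t=n\kappa$ in the notation $\lesssim$. Let $\gamma$ be one of the curves \eqref{curves}, and let $C_0$ be the orthogonal projection of $C$ onto $\ker A$. We begin with some consequences of the definition of $\kappa$.

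\begin{lemma}\label{basic}
We have $s_{\min}(A)\ge\kappa^{-1}$, $\ \|X_*\|,\|S_*\|\le\kappa^2$, and $\|b\|,\|C_0\|\ge\kappa^{-2}$.
\end{lemma}

\begin{proof}
The first bound follows from $J^*(\eta,0,0)=(A^*\eta,0,0)$. Next, $J(X_*,0,0)=(b,0,0)$, and $J(0,\eta,S_*)=(0,C_0,0)$ for a suitable $\eta$. Hence $\|X_*\|\le\kappa\|b\|$ and $\|S_*\|\le\kappa\|C_0\|$.

Since $b\ne0$, the matrix $X_*$ has an eigenvalue $x>0$. Let $E\in\cS$ be a rank one projection onto a corresponding eigenvector. Then $J^*(0,0,E)=(0,0,xE)$, so $x\ge\kappa^{-1}$. In the same way, $C\notin\im A^*$ gives $\|S_*\|\ge\kappa^{-1}$. The claims follow.
\end{proof}

In particular, $y=(AA^*)^{-1}A(C-S)$ is an affine function of $S$ with Lipschitz constant at most $\kappa$. So upper bounds for $S$ and its derivative carry over to $y$. The next lemma extends the path across $\mu=0$ and controls its size and speed.

\begin{lemma}\label{zero}
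Let $\rho=1/(4\kappa^2\sqrt n)$. The central path extends holomorphically to $|\mu|<\rho$, where it stays within $1/(2\kappa)$ of the optimal triple. For all real $\mu>0$,
\begin{equation}\label{speed}
\|X(\mu)\|+\|S(\mu)\|\lesssim1+\mu,\qquad\|\gamma'(\mu)\|^{-1}\lesssim(1+\mu)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The difference $\Delta=(U,\eta,V)$ between a central point and the optimal triple satisfies
\[
\Delta=J^{-1}(0,\,0,\,\mu I-U\circ V).
\]
For complex $|\mu|<\rho$, the right side maps the ball $\|\Delta\|\le1/(2\kappa)$ into itself, with Lipschitz constant at most $1/\sqrt2$. Its fixed point is holomorphic in $\mu$ and real for real $\mu$. The central path converges to the unique optimal triple, so it agrees with this fixed point for small $\mu>0$. By analyticity they agree on $(0,\rho)$.

Let $\mu_0=\rho/8$. Then $X(\mu_0)$ and $S(\mu_0)$ have norm $\lesssim1$. So do their inverses, because $X(\mu_0)S(\mu_0)=\mu_0I$. Now \eqref{orth} with $\nu=\mu_0$ gives the first bound in \eqref{speed}.

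Let $\Pi_0$ be the orthogonal projection onto $\ker A$. Differentiating $A(S^{-1})=b/\mu$ and $\Pi_0(X^{-1})=C_0/\mu$ gives
\[
A(XS'X)=b,\qquad\Pi_0(SX'S)=C_0 .
\]
Together with Lemma~\ref{basic} and $S'=-A^*y'$, this gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{det}]
The curve $\gamma$ is regular by \eqref{speed}. We cut it into three parts.

\emph{The end at $\mu=0$.} By Lemma~\ref{zero} and Cauchy's estimate, $\|\gamma'\|\lesssim1$ on the disc $|\mu-\mu_0|\le\rho/2$. By Lemma~\ref{jensen} and \eqref{speed}, the part $0<\mu\le\mu_0$ has total curvature $O(\log t)$.

\emph{The middle part.} Take the central point at some $\mu_1>0$ as the base point in \eqref{scale}. Write $I=p+q$ with $p\in L$ and $q\in L^\perp$. Then $\|p\|,\|q\|\le\sqrt n$. Apply Lemma~\ref{fix} with $P_0=\delta p$ and $Q_0=\delta q$. For real $\delta$ the solution is the central point at $\mu=\mu_1(1+\delta)$. Hence the path extends holomorphically to $|\delta|<1/(8\sqrt n)$, with $\|P\|,\|Q\|\le1/4$.

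Suppose that $\mu_0\le\mu_1\le1200\kappa$. Then \eqref{speed} and Cauchy's estimate give $\|\gamma'\|\lesssim1$ for $|\delta|\le1/(16\sqrt n)$. By Lemma~\ref{jensen}, the part $|\delta|\le1/(32\sqrt n)$ has total curvature $O(\log t)$. The interval $[\mu_0,1200\kappa]$ is covered by $O(\sqrt n\log t)$ such parts. Its contribution is therefore $O(\sqrt n\log^2t)$.

\emph{The end at $\mu=\infty$.} In the construction above, $P=\delta p+O(\delta^2)$ and $Q=\delta q+O(\delta^2)$ as $\delta\to0$. So at $\mu=\mu_1$ we have
\[
\frac{d}{d\mu}\langle C,X\rangle=\langle S_1,X'\rangle=\|p\|^2,\qquad
\frac{d}{d\mu}\langle b,y\rangle=-\langle X_1,S'\rangle=-\|q\|^2 .
\]
Suppose first that $\omega=v-\beta$. Then $\int_0^\infty\|q\|^2d\mu\le\kappa$. So we can choose the base point $\mu_1\in[600\kappa,1200\kappa]$ with $\|q\|\le1/24$.

Apply Lemma~\ref{fix} with $P_0=\delta q$ and $Q_0=-\delta q$, for $|\delta|<3$. Let $\tilde X(\delta)$ and $\tilde S(\delta)$ be the resulting matrices in \eqref{scale}. They are holomorphic and have norm $\lesssim1$. Since $q-I\in L$, for real $\delta$ they are positive definite and satisfy
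\[
A\tilde X=(1+\delta)b,\qquad\tilde S\in C+\im A^*,\qquad\tilde X\tilde S=\mu_1I .
\]
Thus, for $\delta>-1$, the pair $(\tilde X/(1+\delta),\tilde S)$ is the central point at $\mu=\mu_1/(1+\delta)$. It follows that
\[
X'(\mu)=\frac1{\mu_1}\Big(\tilde X-(1+\delta)\frac{d\tilde X}{d\delta}\Big),\qquad
S'(\mu)=-\frac{(1+\delta)^2}{\mu_1}\,\frac{d\tilde S}{d\delta}.
\]
The right sides are holomorphic in $\delta$ and have norm $\lesssim1$ for $|\delta|\le2$. The interval $-1<\delta\le0$ corresponds to all of $\mu\ge\mu_1$. By Lemma~\ref{jensen} and \eqref{speed}, this part has total curvature $O(\log t)$.

If instead $\omega=\alpha-v$, we choose $\mu_1$ in the same interval with $\|p\|\le1/24$, and take $P_0=-\delta p$ and $Q_0=\delta p$. Then $A\tilde X=b$ and $\tilde S\in(1+\delta)C+\im A^*$. The same argument applies with the roles of $X$ and $S$ exchanged.

Adding the three contributions proves the theorem.
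\end{proof}

\section{Proof of Lemma~\ref{tail}}\label{sec:tail}

We first describe the law of the optimal solution. Let $Z\in\cS$ be invertible, with eigenvalues $z_i$. An orthonormal eigenbasis in each block gives the usual orthonormal basis of $\cS$, indexed by the unordered pairs $e=\{i,j\}$ within a block, with $i=j$ allowed. We call $e$ \emph{positive}, \emph{negative} or \emph{mixed} according to the signs of $z_i$ and $z_j$. Put
\[
d_e=\frac{(z_i)_++(z_j)_+}{|z_i|+|z_j|}.
\]
We view $A$ as an $m\times N$ matrix in this basis. Let $A_1$ consist of its positive columns, and $A_2$ of its positive and mixed columns.

\begin{lemma}\label{law}
Conditionally on $\cF$, the optimal triple is almost surely unique, and $Z=X_*-S_*$ is invertible. If $\varphi$ is the density of $D$, then $(A,Z,y_*)$ has density proportional to
\[
\varphi(A,\ AZ_+,\ A^*y+Z_-)\;\Theta(A,Z),\qquad
\Theta(A,Z)=\sum_{|B|=m}\det(A_B)^2\prod_{e\in B}d_e\prod_{e\notin B}(1-d_e).
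\]
Here $A_B$ is the submatrix with columns in $B$. In particular, $A_1$ is almost surely injective and $A_2$ is almost surely onto.
\end{lemma}

\begin{proof}
Fix a surjective $A$. The map $\Phi(Z,y)=(AZ_+,A^*y+Z_-)$ is Lipschitz between two spaces of dimension $N+m$. Its fiber over $(b,C)$ is the image, under $(X,y,S)\mapsto(X-S,y)$, of the set of feasible triples with zero duality gap. Hence the fibers are convex.

The image of $\Phi$ lies in the convex cone of all $(b,C)$ for which both programs are feasible. It contains the interior of this cone, which is the slice of $\cF$. The boundary of the cone is a null set. By the area formula \cite{EG}, almost every fiber is countable and avoids the null set $\{\det Z=0\}$. So almost every fiber over $\cF$ is one point, and the density is $\varphi\,|\det\mathrm D\Phi|$ up to normalization.

The derivative of $Z\mapsto Z_+$ is the diagonal map $\Gamma$ with entries $d_e$ \cite{Bh}. Thus
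\[
\mathrm D\Phi(H,\eta)=(A\Gamma H,\ A^*\eta-H+\Gamma H).
\]
For a diagonal $\Gamma$ with entries in $(0,1)$, the determinant of this map is $\pm\det(1-\Gamma)\det(A\Gamma(1-\Gamma)^{-1}A^*)$. By the Cauchy--Binet formula it equals $\pm\Theta$. This identity is polynomial in the $d_e$, so it also holds when some of them are $0$ or $1$. Finally, a nonzero term of $\Theta$ has a set $B$ that contains all positive pairs and no negative pair.
\end{proof}

The following is a quantitative form of the invertibility criterion of Alizadeh, Haeberly and Overton \cite{AHO}.

\begin{lemma}\label{jac}
Let $t\ge n$. Suppose that $Z=X_*-S_*$ is invertible, $A_1$ is injective and $A_2$ is onto. If $\|A\|$, $\|Z\|$, $\|Z^{-1}\|$, $1/s_{\min}(A_1)$ and $1/s_{\min}(A_2)$ are at most $t$, then $J$ is invertible and $\|J^{-1}\|\lesssim1$.
\end{lemma}

\begin{proof}
Suppose that $J(U,\eta,V)=(r_1,r_2,r_3)$ has norm at most $1$, and let $M=\|(U,\eta,V)\|$. It suffices to show $M\lesssim1$. The third equation gives $|V_e|\lesssim1$ for positive $e$ and $|U_e|\lesssim1$ for negative $e$. For mixed $e$ with $z_i>0>z_j$, it reads
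\[
|z_j|\,U_e+z_iV_e=2r_{3,e}.
\]
The first two equations give $|\langle U,V\rangle|=|\langle U,r_2\rangle-\langle r_1,\eta\rangle|\le2M$. Expanding $\langle U,V\rangle$ in coordinates, we obtain
\[
\sum_{e\text{ mixed}}\frac{|z_j|}{z_i}\,U_e^2\lesssim M .
\]
Hence the mixed entries of $U$ and $V$ are $\lesssim1+\sqrt M$.

The second equation, restricted to the positive and mixed entries, now gives $\|A_2^*\eta\|\lesssim1+\sqrt M$. So the same bound holds for $\eta$, and then for all of $V$. The first equation and the injectivity of $A_1$ give it for the positive entries of $U$. Thus $M\lesssim1+\sqrt M$, and so $M\lesssim1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{tail}]
Fix $t\ge n/\sigma$, and note that $t\ge2$ and $N\le t^2$. We proceed in six steps. In each step we discard an event of conditional probability at most $1/(6t)$, and afterwards we work on its complement.

Steps 2 to 6 use Lemma~\ref{line} in the following way. We fiber the probability space into lines or rays, along which $D$ is an affine function of a parameter $s$. On each fiber the density has the form in Lemma~\ref{line}, with $k\le N+1$ and $\psi=\|D(s)-\bar D\|^2/(2\sigma^2)$. Let $E$ be an event on which $\|D\|\lesssim1$ and $\|dD/ds\|\lesssim1$. Then we can take $\Lambda=t^{O(1)}$, and Fubini's theorem gives:
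\begin{equation}\label{principle}
\text{if $E$ meets every fiber in length at most $\varepsilon$, then }\ \Prob\{E\mid\cF\}\lesssim\varepsilon .
\end{equation}
In each step the threshold $T$ or $1/\varepsilon$ is a fixed power of $t$, chosen large enough in terms of the earlier steps.

\emph{Step 1: $\|D\|\lesssim1$.} Let $A_0$ have orthonormal rows. The ball of radius $1/(4+4\sqrt n)$ around $(A_0,A_0I,I)$ lies in $\cF$. Indeed, for an instance in this ball, $X=I+A^*(AA^*)^{-1}(b-AI)$ and $(y,S)=(0,C)$ are strictly feasible. Hence $\Prob\{\cF\}\ge\exp(-t^{O(1)})$. On the other hand,
\[
\Prob\{\|D\|>T\}\le\exp\big(t^{O(1)}-(T-1)^2/4\big).
\]
Dividing the two bounds gives the claim.

\emph{Step 2: $|v|\lesssim1$ and $\omega\lesssim1$.} We keep $b$ and $C$ fixed and use the lines $D_s=(A_s,b,C)$, where
\[
A_sX=AX-s\langle C,X\rangle\,b .
\]
Let $D\in\cF$. If $X$ is feasible for $D$ with value $u$ and $su<1$, then $X/(1-su)$ is feasible for $D_s$ with value $u/(1-su)$. The same statement holds for a dual feasible pair $(y,S)$ with value $u$. Apply this to central points with $\mu\to0$. We find that for $sv<1$ the instance $D_s$ is strictly feasible, with optimal value $v/(1-sv)$. Also, $A_s$ is onto for all but finitely many $s$. So the half-line condition of Lemma~\ref{line} holds.

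If $v>0$ and $s>0$, then $D_{-s}$ has optimal value less than $1/s$. Hence the set $\{v>T\}$ has diameter at most $1/T$ on each line. The same holds for $\{v<-T\}$.

Next let $\alpha(D)>T$ and $s\ge2/T$. Choose a feasible $X$ for $D$ with value $u>T$. Every $(y,S)$ that is feasible for $D_s$ satisfies
\[
0\le\langle X,S\rangle=u+(su-1)\langle b,y\rangle .
\]
So $\beta(D_s)\ge-2/s\ge-T$. Hence the set $\{\alpha>T,\ \beta<-T\}$ has diameter at most $2/T$ on each line. Outside these three sets we have $|v|\le T$ and $\omega\le2T$. Now apply \eqref{principle}.

\emph{Step 3: $\|Z\|\lesssim1$.} Replacing $C$ by $C+sI$ with $s\ge0$ preserves $\cF$. For two points $s_1<s_2$ of $\cF$ on such a line, $X_*(s_2)$ is feasible at $s_1$. Therefore
\[
(s_2-s_1)\tr X_*(s_2)\le v(s_2)-v(s_1).
\]
Replacing $b$ by $b+sAI$ with $s\ge0$ also preserves $\cF$. On such a line $y_*(s_2)$ is feasible at $s_1$, which gives
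\[
(s_2-s_1)\big(\tr S_*(s_2)-\tr C\big)\le v(s_1)-v(s_2).
\]
Since $|v|\lesssim1$, the events $\tr X_*>T$ and $\tr S_*-\tr C>T$ meet the respective lines in length $\lesssim1/T$. Apply \eqref{principle}.

\emph{Step 4: $\|y_*\|\lesssim1$.} Write the equations $AX=b$ as $\langle a_j,X\rangle=b_j$. Fix $i$, and fix $C$ and all equations other than the $i$th. Write
\[
(a_i,b_i)=\sum_{j\ne i}\lambda_j(a_j,b_j)+(V,\tau),\qquad V\perp a_j\ \text{ for all } j\ne i .
\]
This is a linear change of variables. Multiplying $(V,\tau)$ by a positive number is an invertible row operation, so it preserves $\cF$. We use polar coordinates for $(V,\tau)$, with radius $s$. On each ray in $\cF$ the density is proportional to $s^{N-m+1}e^{-\psi(s)}$.

Since $\tau=\langle V,X_*\rangle$, the event $\|V\|\le\varepsilon$ implies $s\lesssim\varepsilon$. By \eqref{principle} and a union bound, we may assume that each row of $A$ has distance at least $t^{-O(1)}$ from the span of the others. Then $1/s_{\min}(A)\lesssim1$. As $A^*y_*=C-S_*$, the claim follows.

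\emph{Step 5: $\|Z^{-1}\|\lesssim1$.} We now use the density of Lemma~\ref{law}, and we parametrize $Z$ by its eigenvectors and eigenvalues. By Weyl's integration formula, this introduces the factor $\prod|z_i-z_j|$ over the pairs $i<j$ within a block.

Add $s$ to all positive eigenvalues and keep everything else fixed. The fiber is the ray on which these eigenvalues remain positive. Along it $D$ is affine, with $\|dD/ds\|\le\sqrt n\,\|A\|$. The factors $|z_i-z_j|$ of pairs with equal signs are constant. Those of the mixed pairs equal $|z_i|+|z_j|$, and they cancel the denominators in $\Theta$. So the density is $e^{-\psi}$ times a polynomial in $s$ of degree at most $N$.

The event that the least positive eigenvalue is at most $\varepsilon$ has length $\varepsilon$ on each ray. Apply \eqref{principle}, and treat the negative eigenvalues in the same way.

\emph{Step 6: $1/s_{\min}(A_1)\lesssim1$ and $1/s_{\min}(A_2)\lesssim1$.} We keep the density of Lemma~\ref{law} and fix $Z$ and $y$. Select a column of $A_1$ and fix all other columns of $A$. Since $A_1$ has at most $m$ columns, we can choose measurably a unit vector $\xi$ orthogonal to the other columns of $A_1$. Move the selected column along $\xi$.

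Each minor of $A$ is affine in $s$, so $\Theta$ has degree at most two. The instance $D$ is affine in $s$, with $\|dD/ds\|\le1+\|Z\|+\|y\|$. The distance from the column to the span of the other columns of $A_1$ is at least the absolute value of its component along $\xi$. So this distance is at most $\varepsilon$ on a set of length at most $2\varepsilon$.

The matrix $A_2$ has at least $m$ columns. So the same argument applies to a row of $A_2$, moved along a unit vector orthogonal to its other rows. The claim follows from \eqref{principle} and a union bound.

Outside an event of conditional probability $1/t$, Lemma~\ref{jac} now gives $\|J^{-1}\|\lesssim1$. The events $b=0$ and $C\in\im A^*$ are null, because $1\le m<N$. Together with Steps 1 and 2, this shows $\kappa(D)\le t^{O(1)}$.
\end{proof}

\section{Linear programs with integer data}\label{sec:int}

Theorem~\ref{det} also gives a bound without any randomness. Let all blocks have size one, so that $A$ is an $m\times n$ matrix and $C$ is a vector. Suppose that the data are integers. Let $\Delta$ be the largest absolute value of a minor of $\left(\begin{smallmatrix}A&b\\ C^T&0\end{smallmatrix}\right)$.

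\begin{corollary}
Let $D\in\cF$. Suppose that the primal or the dual feasible set is bounded, and that there is an optimal basis whose basic variables and nonbasic reduced costs are all positive. Then $K(D)=O(\sqrt n\log^2(n\Delta))$.
\end{corollary}

\begin{proof}
The optimal triple is unique, $b\ne0$ and $C\notin\im A^*$. The matrices $A_1$ and $A_2$ both equal the optimal basis matrix. By Cramer's rule, its inverse has norm at most $m\Delta$, and all $|z_i|$ lie in $[1/\Delta,\Delta]$. So Lemma~\ref{jac} gives $\|J^{-1}\|\le(n\Delta)^{O(1)}$. The objective value at any primal or dual vertex lies in $[-\Delta,\Delta]$, so $\omega\le2\Delta$. Thus $\kappa(D)\le(n\Delta)^{O(1)}$.
\end{proof}

\section{Comparison with previous work}\label{sec:comp}

Counting the intersections of the Gauss image with hyperplanes is the method of \cite{DMS}, where the count is bounded by B\'ezout's theorem. In \cite{DSV} the bound is refined in terms of the matroid of the constraints. Both papers treat linear programs and average over all bounded cells. Their bounds are independent of $n$, so in that model they are better than ours when $m$ is below about $\sqrt n$. They do not apply to a perturbation of one given cell. Combining Crofton's formula with Jensen's formula is classical in the study of nodal sets; see Donnelly and Fefferman \cite{DF}.

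For semidefinite programs, the degree of the central curve is studied in \cite{BM,HST}. The general bound of \cite{BM} is $2^{O(m+n^2)}$. We know of no earlier polynomial bound on the expected total curvature. The curvature integral of Sonnevend, Stoer and Zhao \cite{SSZ}, which Monteiro and Tsuchiya \cite{MT} bound by a condition number, is a different quantity. It is measured in the local norms of the barrier.

Analyticity of the path at $\mu=0$ under strict complementarity is due to Halick\'a \cite{Hal}. The use of $\|J^{-1}\|$ as a condition number follows Nayakkankuppam and Overton \cite{NO}. Lemma~\ref{tail} belongs to the line of smoothed condition estimates that began with \cite{DST,ST03}; see also the recent preprint \cite{almost} on the typical complexity of semidefinite programming. We use it only as a tool, and we prove it because we need it conditionally on feasibility. Integration over the eigenvalues of the optimal pair is used for Gaussian programs in \cite{AB}.

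Steering a central path with redundant inequalities is an idea of Deza, Nematollahi and Terlaky \cite{DNT}. Nematollahi and Terlaky \cite{NT} use it on Klee--Minty cubes to force $\sqrt n$ sharp turns, up to logarithmic factors. The staircase of Section~\ref{sec:ex} is a simpler construction of this kind, chosen so that its stability is easy to check.

\section{Discussion}\label{sec:disc}

For $\sigma=n^{-a}$, the largest smoothed total curvature of a linear or semidefinite program lies between constant multiples of $\sqrt n$ and $\sqrt n\log^2n$. We have not closed this logarithmic gap. One logarithm counts the scales of $\mu$, and the other comes from Jensen's formula.

The lower bound needs a small perturbation. It says nothing about the purely Gaussian case, where the true order may be smaller than $\sqrt n$. Finally, our results concern the Euclidean geometry of the path. They do not by themselves improve the iteration bounds of interior point methods.

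\end{document}
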